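\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Displacement exponents for Brownian polymers]{Displacement exponents for Brownian polymers with long-range interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
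We study a one-dimensional Brownian polymer $X$ in its stationary Gaussian environment. The Fourier transform of the interaction kernel is of order $|p|^\alpha$ at the origin, where $0<\alpha<1$. Under a mild regularity condition on the kernel we prove that $\Ee X_t^2$ is of order $t^{4/(3+\alpha)}$, as conjectured by Tarr\`es, T\'oth and Valk\'o.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Our aim is to determine how far a Brownian polymer with long-range interaction travels in time $t$. We start with the model and with the conjecture that motivates this work. After that we describe related results and the ideas behind the proof.

The polymer is the first component of the solution to
\begin{align}
 dX_t&=dB_t+\zeta_t(X_t)\,dt,\label{eqX}\\
 d\zeta_t(x)&=b'(X_t-x)\,dt,\qquad x\in\R,\label{eqzeta}
\end{align}
where $B$ is a Brownian motion and $b$ is a smooth, integrable, positive definite function. Equations of this type go back to \cite{NRW,DR}; they are continuous versions of the ``true'' self-avoiding walk of \cite{APP}. Tarr\`es, T\'oth and Valk\'o \cite{TTV} found that the environment seen from $X_t$ is stationary if $\zeta_0$ is a centered Gaussian field with covariance $b$. Working in this regime, and assuming that $\wh b(p)\asymp|p|^\alpha$ near $0$ with $|\alpha|<1$, they proved
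\begin{equation}\label{old}
 t^{(5-2\alpha+\alpha^2)/4}\lesssim \Ee X_t^2\lesssim t^{(3-\alpha)/2},
\end{equation}
with the lower bound understood in the sense of Laplace transforms. They conjectured \cite[Conjecture 2]{TTV} that
\begin{equation}\label{conj}
 \Ee X_t^2\asymp t^{4/(3+\alpha)}.
\end{equation}
Giles and Gr\"afner \cite{GG} have extended \eqref{old} to singular kernels. We know of no improvement of either exponent in \eqref{old} for $0<\alpha<1$.

Our main result, Theorem \ref{main}, establishes \eqref{conj} for every $\alpha\in(0,1)$, at all times $t\ge1$ and with no logarithmic corrections. For instance, when $\alpha=1/2$ the exponents in \eqref{old} are $17/16$ and $5/4$, and we show that the true one is $8/7$. We need one hypothesis which is not made in \cite{TTV}: either the force $-b'$ does not change sign far from the origin, or $|p|^{-\alpha}\wh b(p)$ is Lipschitz near $0$. We do not prove \eqref{conj} for kernels which have neither property, and we do not treat $\alpha\le0$. Note that $\alpha<0$ cannot occur when $b$ is integrable.

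Sharp one-dimensional results are known for walks repelled by their local time on the adjacent edges, see \cite{Toth,TW} and, for recent developments, \cite{KMMP}. They depend on Ray--Knight theorems, that is, on a Markov property of the local time in the space variable. No such property is available here, since $b$ has a heavy tail. For polymers in higher dimensions see \cite{HTV,CG}, and for the superballistic regime see \cite{MT}.

A related model was studied by Burdzy, Kulczycki and Schilling \cite{BKS}. They considered a process on the circle with an inert drift $g(Y_t)S_t$, where $dS_t=g'(Y_t)\,dt$. The stationary law is the product of a uniform and a Gaussian distribution, and this remains so when the Brownian noise used in \cite{BBCH} is replaced by a jump noise. The same law appears when the memory acts on the jump rates \cite{BKS2}. The system \eqref{eqX}--\eqref{eqzeta} is an inert drift with infinitely many memory variables: if, formally, $b(x-y)=\sum_i g_i(x)g_i(y)$ and $\zeta_t=\sum_i S^i_tg_i$, then \eqref{eqzeta} reads $dS^i_t=g_i'(X_t)\,dt$; compare \cite{BCG}. We use a jump mechanism whose stationary law has a similar product form and which is, in addition, \emph{monotone}. The polymer is then compared with this jump process.

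The proof has two technical parts, which may be useful elsewhere. Section \ref{sec3} deals with the jump process, a long-range version of the walk in \cite{Toth}; Gaussian-type stationary measures for walks of this kind appear in \cite{ETW}. As $\wh b(0)=0$, the interaction is attractive at long distances, and this allows a coupling by the arrow systems of Holmes and Salisbury \cite{HS}. Consequently a certain hitting probability is a monotone function of the starting point, as for the excited walks of Zerner \cite{Ze}. A summation by parts then bounds the diffusivity at scale $R$ by the oscillation of the Gaussian potential at that scale, which is $R^{(1-\alpha)/2}$. This gives the sharp exponent.

Section \ref{sec4} transfers the bound to the polymer, for which we have no monotonicity. The plan of estimating a monotone model first and comparing resolvents afterwards is borrowed from the theory of exclusion processes \cite{BS,Se,QV}. Here the two models have different Gaussian measures, and Proposition \ref{compare} gives an explicit map between their resolvent equations.

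\subsection{Notation}
The following symbols are used throughout.

\medskip
\begin{center}
\begin{footnotesize}
\begin{tabular}{l|p{10cm}}
$\wh f(p)$ & $\int e^{-ipx}f(x)\,dx$;\\ \hline
$\nu$, $H$ & $2/(3+\alpha)$ and $(1-\alpha)/2$; thus $1/\nu=2-H$ and $\nu>1/2$;\\ \hline
$X^*_t$ & $\sup_{s\le t}|X_s|$;\\ \hline
$\|\cdot\|$, $\ip{\cdot}{\cdot}$ & norm and scalar product of square integrable random variables;\\ \hline
$\hh$, $|f|$ & the real Hilbert space of $f\in L^2(\R;\mathbb C)$ with $f(-k)=\overline{f(k)}$, and its norm; its scalar product is also written $\ip{\cdot}{\cdot}$;\\ \hline
$f_x(k)$ & $e^{ikx}f(k)$, for $f\in\hh$;\\ \hline
$q$ & $k_1+\dots+k_n$, for a function of $k_1,\dots,k_n$;\\ \hline
$\|\cdot\|_\pm$ & the norms \eqref{norms}, which depend on $\lambda$.
\end{tabular}
\end{footnotesize}
\end{center}

\medskip\noindent
The letter $C$ stands for finite positive constants which need not be the same at each occurrence. They may depend on the kernel but not on $t$, $R$, $\lambda$ or $\eps$.

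\section{A diffusion with infinite-dimensional inert drift}\label{sec2}

We make the following assumptions.
\begin{enumerate}
\item[(A1)] The function $b\in L^1(\R)\cap C^\infty(\R)$ is real and $\wh b\ge0$. For some $\alpha\in(0,1)$ we have $C^{-1}|p|^\alpha\le\wh b(p)\le C|p|^\alpha$ in a neighborhood of $0$.
\item[(A2)] Either (a) $|p|^{-\alpha}\wh b(p)$ is Lipschitz on some interval $(0,p_0)$, or (b) $b$ is monotone on some half-line $[x_0,\infty)$.
\end{enumerate}
An example is $\wh b(p)=|p|^\alpha e^{-p^2}$. Condition (A2) enters only through the next lemma.

\begin{lemma}\label{tail}
There is an even integrable function $J\ge0$, nonincreasing on $[0,\infty)$, with the following property. If
\begin{equation}\label{Theta}
 \Theta(p)=\int(1-\cos px)J(x)\,dx,
\end{equation}
then $\Theta/\wh b$ extends to a Lipschitz function on a neighborhood of $0$, with value $1$ at $0$.
\end{lemma}

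\begin{proof}
In case (a) take $J(x)=A\max(1,|x|)^{-1-\alpha}$. Then $\Theta(p)=AC_\alpha|p|^\alpha+p^2S(p)$, where $C_\alpha>0$ and $S$ is smooth. It suffices to choose $A$ so that $AC_\alpha=\lim_{p\to0}|p|^{-\alpha}\wh b(p)$.

In case (b) we may assume $x_0>0$. Take $J(x)=-b(\max(|x|,x_0))$. This function has constant sign and is monotone in $|x|$. Since $\wh b(0)=0$ and $b+J$ has compact support, $\wh b(p)=\Theta(p)+p^2S(p)$ with $S$ smooth. By (A1), $\Theta(p)\asymp|p|^\alpha$ near $0$. Hence $J\ge0$, and $J$ is nonincreasing on $[0,\infty)$. For $p>0$, Fubini's theorem gives
\begin{align*}
 \Theta(p)&=\frac2p\int_0^\infty(py-\sin py)\,(-dJ(y)),\\
 \Theta'(p)&=\frac2{p^2}\int_0^\infty(\sin py-py\cos py)\,(-dJ(y)).
\end{align*}
We have $|\sin y-y\cos y|\le C(y-\sin y)$ for $y\ge0$, so $|\Theta'(p)|\le C\Theta(p)/p$. Therefore $\wh b/\Theta=1+p^2S/\Theta$ tends to $1$ at $0$ and has derivative $O(p^{1-\alpha})$.
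\end{proof}

Let $\pi$ be the law of the smooth centered Gaussian field $\omega$ with $\Ee\,\omega(x)\omega(y)=b(x-y)$. From now on $(X,\zeta)$ solves \eqref{eqX}--\eqref{eqzeta} with $X_0=0$, and $\zeta_0$ has law $\pi$ and is independent of $B$. Put $\eta_t(x)=\zeta_t(X_t+x)$ and $\varphi(\omega)=\omega(0)$, so that
\begin{equation}\label{additive}
 X_t=B_t+\int_0^t\varphi(\eta_s)\,ds.
\end{equation}
We use two facts from \cite[Theorem 1 and Section 2.3]{TTV}. First, $\eta$ is a stationary Markov process with marginal law $\pi$; in particular, $X$ has stationary increments. Second, $(-\eta_{t-s})_{0\le s\le t}$ has the same law as $(\eta_s)_{0\le s\le t}$.

We will write the generator of $\eta$ in terms of the Wiener chaos expansion, for which we refer to \cite{Ja}. Let $W$ be white noise, regarded as the isonormal process on $\hh$, and let $\gamma$ be its law. We identify $u\in L^2(\gamma)$ with its sequence of symmetric kernels $u_n(k_1,\dots,k_n)$, $n\ge0$. Then $\|u\|^2=\sum_n n!\int|u_n|^2$, and $W(f)$ has the single kernel $f$. Define translations by $(\tau_xW)(f)=W(f_x)$. The unitary operator $U_xu=u\circ\tau_x$ multiplies the kernels by $e^{ixq}$, and its generator $\nabla$ multiplies them by $iq$. For an even real function $h$ put
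\begin{align*}
 (a^*(h)u)_n&=\frac1n\sum_{j=1}^nh(k_j)\,u_{n-1}((k_i)_{i\ne j}),\\
 (a(h)u)_n&=(n+1)\int h(k)\,u_{n+1}(k,k_1,\dots,k_n)\,dk,\\
 G_h&=\tfrac12\nabla^2+a^*(h)\nabla+\nabla a(h).
\end{align*}
If $h\in\hh$, then $a(h)$ is the derivative in the direction $h$ and $a^*(h)$ is its adjoint. As maps between the chaoses of orders $n-1$ and $n$, both have norm $\sqrt n\,|h|$. For $\lambda>0$ we set
\begin{equation}\label{norms}
 \|u\|_\pm^2=\sum_{n\ge0}n!\int(\lambda+q^2/2)^{\pm1}|u_n|^2 .
\end{equation}

Now let $h=(\wh b/2\pi)^{1/2}$. This function is bounded and belongs to $\hh$. The field $\omega(x)=W(h_x)$ has law $\pi$, so we can regard $L^2(\pi)$ as a subspace of $L^2(\gamma)$, with $\varphi=W(h)$. Let $\calP$ be the set of real polynomials in the variables $\int v(x)\omega(x)\,dx$, where $v$ is real and $\wh v\in C_c^\infty$. For $g\in\calP$, It\^o's formula gives, as in \cite[Section 2.3]{TTV},
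\begin{equation}\label{ito}
 g(\eta_t)-g(\eta_0)-\int_0^tG_hg(\eta_s)\,ds=\int_0^t\nabla g(\eta_s)\,dB_s .
\end{equation}

Let $\calH_{L,K}$ consist of those $u\in L^2(\gamma)$ whose kernels vanish unless $n\le L$ and all $k_i$ lie in $(-K,K)\cap\{h>0\}$. The set $\calP\cap\calH_{L,K}$ is dense in $\calH_{L,K}$, and the union of these spaces is dense in $L^2(\pi)$. On each of them $G_h$ is bounded, and $\lambda-\frac12\nabla^2$ is bounded and has a bounded inverse.

The following estimate is standard, compare \cite{SVY}.

\begin{lemma}\label{trick}
If $e\in L^2(\pi)$ and $\lambda=1/t$, then $\big\|\int_0^te(\eta_s)\,ds\big\|\le C\sqrt t\,\|e\|_-$.
\end{lemma}

\begin{proof}
Let $g\in\calP$. The left hand side of \eqref{ito} has norm $\sqrt t\,\|\nabla g\|$. Apply this also to the function $g(-\omega)$ and the process $-\eta_{t-s}$. The map $\omega\mapsto-\omega$ changes the sign of the odd chaoses, so it transforms $G_h$ into $\nabla^2-G_h$. Hence
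\[
 g(\eta_0)-g(\eta_t)-\int_0^t(\nabla^2-G_h)g(\eta_s)\,ds
\]
has the same norm. Adding the two expressions, we get $\|\int_0^t\nabla^2g(\eta_s)\,ds\|\le2\sqrt t\,\|\nabla g\|$. For $e=(\lambda-\frac12\nabla^2)g$ it follows that
\[
 \Big\|\int_0^te(\eta_s)\,ds\Big\|\le\|g\|+\sqrt t\,\|\nabla g\|\le C\sqrt t\,\|g\|_+=C\sqrt t\,\|e\|_- .
\]
Such functions $e$ are dense in $L^2(\pi)$, and both sides are continuous in $e$.
\end{proof}

\begin{proposition}\label{corrector}
For every $\lambda\in(0,1]$ there is $g\in\calP$ such that
\[
 \|g\|_++\|(\lambda-G_h)g-\varphi\|_-\le C\lambda^{1/2-\nu}.
\]
\end{proposition}

This is the heart of the matter, and its proof occupies Sections \ref{sec3} and \ref{sec4}. We first derive the main result from it.

\begin{theorem}\label{upper}
We have $\|X^*_t\|\le Ct^\nu$ for all $t\ge1$.
\end{theorem}

\begin{proof}
Let $\lambda=1/t$, take $g$ from Proposition \ref{corrector}, and put $e=(\lambda-G_h)g-\varphi$. We substitute $\varphi=\lambda g-G_hg-e$ into \eqref{additive}. By \eqref{ito} and Lemma \ref{trick},
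\[
 \|X_t\|\le\sqrt t+3\|g\|+\sqrt t\,\|\nabla g\|+C\sqrt t\,\|e\|_-\le Ct^\nu .
\]
Also $\|X_1^*\|\le C$, by \eqref{additive}. Every interval $[0,s]\subset[0,2^n]$ is a union of dyadic intervals of distinct lengths $2^j\ge1$ and of an initial part of a unit interval. The maximum of $m$ variables of norm $a$ has norm at most $\sqrt m\,a$. Since $\nu>1/2$, we obtain
\[
 \|X^*_{2^n}\|\le\sum_{j=0}^n2^{(n-j)/2}\|X_{2^j}\|+2^{n/2}\|X_1^*\|\le C2^{n\nu}.\qedhere
\]
\end{proof}

The lower bound also comes from the Gaussian law of the memory. A particle which stays in a short interval makes one of the memory variables grow linearly, and stationarity does not allow this.

\begin{lemma}\label{confine}
There is $R_0$ such that $\Pp(X_t^*\le R/2)\le CR^{3+\alpha}/t^2$ for $R\ge R_0$ and $t>0$.
\end{lemma}

\begin{proof}
Fix an even smooth function $\psi\ge0$, not identically zero, supported in $\{1\le|p|\le2\}$. Define a real Schwartz function $v$ by $\wh v(p)=-i\operatorname{sgn}(p)\psi(Rp)$, and let $S_t=\int v(x)\zeta_t(x)\,dx$. By \eqref{eqzeta}, $dS_t=(b'*v)(X_t)\,dt$. For $|x|\le R/2$ and large $R$, (A1) yields
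\[
 (b'*v)(x)=\frac1{2\pi}\int|p|\,\wh b(p)\psi(Rp)\cos(px)\,dp\ge C^{-1}R^{-2-\alpha}.
\]
Put $\Lambda(y,\omega)=\int v(x+y)\omega(x)\,dx$, so that $S_t=\Lambda(X_t,\eta_t)$. Under $\pi$ we have $\|\Lambda(y,\cdot)\|^2\le CR^{-1-\alpha}$ and $\|\partial_y\Lambda(y,\cdot)\|^2\le CR^{-3-\alpha}$. Hence $\Lambda^*(\omega)=\sup_{|y|\le R/2}|\Lambda(y,\omega)|$ satisfies $\|\Lambda^*\|^2\le CR^{-1-\alpha}$. On the event $\{X_t^*\le R/2\}$,
\[
 C^{-1}tR^{-2-\alpha}\le S_t-S_0\le\Lambda^*(\eta_t)+\Lambda^*(\eta_0).
\]
The lemma follows from stationarity and Chebyshev's inequality.
\end{proof}

\begin{theorem}\label{main}
Assume \textup{(A1)} and \textup{(A2)}. Then for all $t\ge1$,
\[
 C^{-1}t^{4/(3+\alpha)}\le(\Ee|X_t|)^2\le\Ee X_t^2\le\Ee\sup_{s\le t}X_s^2\le Ct^{4/(3+\alpha)}.
\]
\end{theorem}

\begin{proof}
In view of Theorem \ref{upper}, only the first inequality needs a proof. Lemma \ref{confine}, with $R$ a small multiple of $t^\nu$, gives $\delta>0$ and $t_0$ such that $\Ee X_t^*\ge\delta t^\nu$ for $t\ge t_0$. Let $t\ge1$ and let $m\ge t_0$ be an integer. We have
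\[
 X^*_{mt}\le\sum_{j=0}^{m-1}|X_{(j+1)t}-X_{jt}|+\max_{0\le j<m}\,\sup_{s\le t}|X_{jt+s}-X_{jt}|.
\]
Taking expectations and using Theorem \ref{upper}, we get
\[
 \delta m^\nu t^\nu\le m\,\Ee|X_t|+C\sqrt m\,t^\nu .
\]
Since $\nu>1/2$, we can fix $m$, independently of $t$, so that $\delta m^\nu\ge2C\sqrt m$. Then $\Ee|X_t|\ge\frac12\delta m^{\nu-1}t^\nu$.
\end{proof}

\begin{remark}
Lemma \ref{confine} does not use (A2). Thus $X_t^*$ is at least of the conjectured order for every kernel satisfying (A1).
\end{remark}

\section{A monotone jump process with memory}\label{sec3}

In this section $J\ge0$ is any even integrable function which is nonincreasing on $[0,\infty)$ and for which the function $\Theta$ in \eqref{Theta} satisfies $\Theta(p)\le C|p|^\alpha$. Put
\[
 \beta=\int J(x)\,dx,\qquad \wt h=(\Theta/2\pi)^{1/2}.
\]
The function $\wt h$ is bounded but in general not square integrable. Nevertheless, if $\|u\|_+<\infty$, then the integrals defining $a(\wt h)u$ converge absolutely almost everywhere, by the Cauchy--Schwarz inequality. All kernels of $G_{\wt h}u$ are then locally square integrable. Let $\wt\varphi$ be the sequence of kernels whose only nonzero member is $\wt\varphi_1=\wt h$. We will prove the following.

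\begin{theorem}\label{reference}
For every $\lambda\in(0,1]$ there is $\wt u\in L^2(\gamma)$ with $\|\wt u\|_+\le C\lambda^{1/2-\nu}$ such that
\begin{equation}\label{refeq}
 (\lambda-G_{\wt h})\wt u=\wt\varphi,
\end{equation}
in the sense that the kernels of each order agree almost everywhere.
\end{theorem}

We obtain $\wt u$ as a limit of resolvents of walks on $\eps\Z$, $0<\eps\le1$. For $y\in\eps\Z$ let $J_\eps(y)=\int_{y-\eps/2}^{y+\eps/2}J(x)\,dx$. This is even and nonincreasing in $|y|$. Define
\[
 h_\eps(k)^2=\frac{\I_{\{|k|\le\pi/\eps\}}}{2\pi}\sum_{y\in\eps\Z}(1-\cos ky)J_\eps(y),\qquad h_\eps\ge0,\qquad c=\eps h_\eps\in\hh .
\]
The functions $h_\eps$ are uniformly bounded and converge pointwise to $\wt h$. For $x,y\in\eps\Z$,
\begin{equation}\label{cov}
 \ip{c_x}{c_y}=\eps\big(\beta\I_{\{x=y\}}-J_\eps(x-y)\big).
\end{equation}
In particular, $|c|^2\le\beta\eps$.

Consider the following Markov chain $(Z_n,W_n)$, where $Z_n\in\eps\Z$ and $W_n$ is a realization of the noise. Given the past, $\sigma_n=\pm1$ with probability $\frac12\big(1\pm\tanh W_n(c_{Z_n})\big)$, and
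\begin{equation}\label{chain}
 Z_{n+1}=Z_n+\eps\sigma_n,\qquad W_{n+1}=W_n+\sigma_n(c_{Z_{n+1}}-c_{Z_n}).
\end{equation}
Here $(w+f)(f')=w(f')+\ip f{f'}$. For a fixed $\eps$ we use only countably many shifts and translations, and they preserve $\gamma$-null sets. The memory seen from the walker, $V_n=\tau_{Z_n}W_n$, is a Markov chain; let $P$ be its transition operator.

Let $W$ have law $\gamma$, let $\sigma$ be an independent uniform sign, and let $\mu$ be the law of $W+\sigma c$. Put
\[
 \theta(V)=\tanh V(c),\qquad F^\sigma(W)=F(W+\sigma c).
\]
The next lemma says that, halfway through a step, the direction of the walker is uniform and the memory is an independent Gaussian field. This is the product form which our chain shares with the processes in \cite{BKS,BKS2}.

\begin{lemma}\label{stationary}
If $V_0$ has law $\mu$, then $(V_0,\sigma_0,V_1)$ has the law of $(W+\sigma c,\,\sigma,\,\tau_{\sigma\eps}W+\sigma c)$. Consequently $\mu$ is stationary, $\Ee(\sigma_0\mid V_1)=\theta(V_1)$, and for $Q,F\in L^2(\mu)$,
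\begin{equation}\label{forms}
 \ip QF_\mu=\frac12\sum_{\sigma=\pm1}\ip{Q^\sigma}{F^\sigma},\qquad
 \ip Q{PF}_\mu=\frac12\sum_{\sigma=\pm1}\ip{Q^\sigma}{U_{\sigma\eps}F^\sigma},
\end{equation}
where the scalar products on the right are those of $L^2(\gamma)$.
\end{lemma}

\begin{proof}
Given $\sigma$, the law of $W+\sigma c$ has density $\exp(\sigma V(c)-|c|^2/2)$ with respect to $\gamma(dV)$. So the conditional mean of $\sigma$ given $W+\sigma c=V$ is $\theta(V)$, and $(V_0,\sigma_0)$ has the law of $(W+\sigma c,\sigma)$. By \eqref{chain}, $V_1=\tau_{\sigma_0\eps}(V_0-\sigma_0c)+\sigma_0c$. This proves the first claim. The others follow because $\tau_{\sigma\eps}W$ has law $\gamma$ and is independent of $\sigma$.
\end{proof}

Fix $\lambda\in(0,1]$ and put
\[
 R=\lambda^{-\nu},\qquad z=(1+\lambda\eps^2)^{-1},
\]
so that $R\ge1$ and $\lambda=R^{H-2}$. Let $T$ be the hitting time of $0$ by $Z$. For $x\in\eps\Z$, $x\le0$, define
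\[
 f(x,w)=\Ee\big(z^T\mid Z_0=x,\ W_0=w\big),\qquad f^\pm(x,w)=f(x,w\pm c_x).
\]
Clearly $f(0,w)=1$ and $0\le f(x,w)\le z^{|x|/\eps}$.

\begin{lemma}\label{monotone}
For every $w$, the function $x\mapsto f^+(x,w)$ is nondecreasing.
\end{lemma}

\begin{proof}
We adapt the combinatorial argument of \cite{HS}. Let $\ell_n(e)$ be the number of crossings, in either direction, of the edge $e=(e_-,e_+)$ during the first $n$ steps. By \eqref{chain},
\[
 W_n(c_y)=W_0(c_y)+\sum_e\ell_n(e)\ip{c_{e_+}-c_{e_-}}{c_y}.
\]
If $y$ is not an endpoint of $e$, then by \eqref{cov} the coefficient of $\ell_n(e)$ is $\eps\big(J_\eps(e_--y)-J_\eps(e_+-y)\big)$. It is nonnegative if $e$ lies to the right of $y$ and nonpositive if $e$ lies to the left.

Fix $x<0$. We construct two walks $Z$ and $Z'$ started from $(x,w+c_x)$, using the same independent uniform variables $\upsilon(y,m)$. At its $m$-th departure from $y$, each walk steps to the right if $\upsilon(y,m)$ does not exceed its current probability of such a step. The only exception is that the first step of $Z'$ is to the right. After that step $Z'$ is in the state $(x+\eps,w+c_{x+\eps})$. So it suffices to prove that the hitting times of $0$ satisfy $T'\le T$.

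Fix an integer $L\ge1$. We force both walks to step to the right at all sites $y\le x-L\eps$, and at all departures with $m>L$. This does not affect the first $L$ steps, and it makes both hitting times finite. As $L$ is arbitrary, it is enough to consider the modified walks.

Let $r_y(m)$ and $r'_y(m)$ be the numbers of steps to the right among the first $m$ departures from $y$. We will show that
\begin{equation}\label{order}
 r_y(m)\le r'_y(m)\quad\text{whenever both sides are defined.}
\end{equation}

\smallskip\noindent\emph{Step 1}. Suppose that $Z_n=Z'_{n'}=y$ and that both walks have left $y$ exactly $m$ times before these moments. Suppose also that \eqref{order} holds at all sites, for the departures which $Z$ and $Z'$ have made before the times $n$ and $n'$, respectively. We claim that
\begin{equation}\label{profile}
 \ell'_{n'}(e)\ge\ell_n(e)\ \text{ for $e$ to the right of $y$},\qquad
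 \ell'_{n'}(e)\le\ell_n(e)\ \text{ for $e$ to the left of $y$}.
\end{equation}
The two paths have the same endpoints. Hence $\ell'_{n'}(e)-\ell_n(e)$ is twice the difference between their numbers of crossings of $e$ in any one fixed direction. For the two edges at $y$, \eqref{profile} therefore follows from $r_y(m)\le r'_y(m)$.

Let $y_1>y$ and assume \eqref{profile} for the edge $(y_1-\eps,y_1)$. Let $Z$ have made $i$ steps to the left and $j$ steps to the right from $y_1$, and define $i',j'$ similarly. Our assumption means that $i\le i'$, and we have to show that $j\le j'$. Suppose that $j>j'$ and put $m_1=i+j'$. Both walks have left $y_1$ at least $m_1$ times. The last departure of $Z$ from $y_1$ was to the left, and it is not among the first $m_1$. Thus
\[
 r_{y_1}(m_1)\ge m_1-(i-1)=j'+1>r'_{y_1}(m_1),
\]
contrary to \eqref{order}. By induction on $y_1$, \eqref{profile} holds to the right of $y$. The other half follows by interchanging left with right and $Z$ with $Z'$.

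\smallskip\noindent\emph{Step 2}. We prove $r_y(m+1)\le r'_y(m+1)$ by induction on $n+n'$, where $n$ and $n'$ are the times of the $(m+1)$-st departures from $y$. By the induction hypothesis, Step 1 applies and $r_y(m)\le r'_y(m)$. If this inequality is strict, or if the step of $Z'$ is forced, there is nothing to prove. Otherwise $\ell'_{n'}=\ell_n$ on the two edges at $y$. Then \eqref{profile} and the signs of the coefficients give $W'_{n'}(c_y)\ge W_n(c_y)$. So $Z'$ steps to the right if $Z$ does, and \eqref{order} is proved.

Finally, apply \eqref{profile} with $y=0$, $m=0$, $n=T$ and $n'=T'$. No edge to the right of $0$ has been crossed, so summation over $e$ gives $T'\le T$.
\end{proof}

The following sums play the role of the potential of the environment. For $r\in\eps\Z$, $r\ge0$, put
\[
 \Psi(r)=\sum_{x\in\eps\Z,\ -r\le x<0}Y_x,\qquad Y_x=1-\exp\big(-2W(c_x)-2|c|^2\big),
\]
and let $\Xi=\sup_r|\Psi(r)|/(R+r)$.

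\begin{lemma}\label{potential}
Under $\gamma$ we have $\limsup_{\eps\to0}\|\Xi\|\le CR^{H-1}$.
\end{lemma}

\begin{proof}
Write $Y_x=2W(c_x)-Y'_x$, and let $\Psi=2\Psi_1-\Psi_2$ be the corresponding decomposition. The usual truncation inequality for characteristic functions gives
\[
 \int_{|x|>s}J(x)\,dx\le\frac s2\int_{-2/s}^{2/s}\Theta(p)\,dp\le Cs^{-\alpha},\qquad s>0.
\]
By \eqref{cov}, the sum of $W(c_x)$ over $r/\eps$ consecutive sites has variance
\[
 \sum_{y\in\eps\Z}\min(r,|y|)J_\eps(y)\le2\int\min(r,|x|)J(x)\,dx\le Cr^{2H}.
\]
The process $\Psi_1$ is Gaussian, so dyadic chaining yields, for $s\ge1$,
\[
 \Big\|\max_{r\le s}|\Psi_1(r)|\Big\|\le C\sum_{j\ge0}\sqrt{j+1}\,(2^{-j}s)^H\le Cs^H .
\]

The variables $Y'_x$ are centered, and
\[
 \Ee Y'_xY'_y=e^{4\ip{c_x}{c_y}}-1-4\ip{c_x}{c_y}.
\]
By \eqref{cov}, $\sum_y|\Ee Y'_xY'_y|\le C\eps^2$. Hence their sum over $r/\eps$ consecutive sites has variance at most $C\eps r$. Decomposing into dyadic blocks, as in the proof of Theorem \ref{upper}, we get
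\[
 \Big\|\max_{r\le s}|\Psi_2(r)|\Big\|\le C\sqrt{\eps s}\,\log(2+s/\eps).
\]
It remains to insert these two estimates into
\[
 \Xi\le2\sum_{j\ge0}(2^jR)^{-1}\max_{r\le2^jR}|\Psi(r)|.
\]
The contribution of $\Psi_1$ is at most $CR^{H-1}$, and that of $\Psi_2$ tends to $0$ with $\eps$.
\end{proof}

Let $N$ be independent of the chain, with $\Pp(N\ge n)=z^n$ for $n\ge0$.

\begin{proposition}\label{walk}
If $Z_0=0$ and $W_0$ has law $\mu$, then $\limsup_{\eps\to0}\Ee Z_N^2\le CR^2$.
\end{proposition}

\begin{proof}
Let $M=\max_{n\le N}Z_n$. Since $M\le\eps N$, all moments of $M$ are finite. The chain and $\mu$ are invariant under the map which sends $x$ to $-x$ and $W$ to the noise $f\mapsto-W(f(-\,\cdot\,))$. Hence $\Ee Z_N^2\le2\,\Ee M^2$.

For $x\le0$ put $m_\pm(x)=\Ee f^\pm(x,W)$, where $W$ has law $\gamma$. By translation invariance,
\begin{equation}\label{mM}
 m_+(x)+m_-(x)=2\,\Pp(M\ge-x).
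\end{equation}
Start the chain from $(x,W+\sigma c_x)$ with $x<0$. By Lemma \ref{stationary}, its next state has the law of $(x+\sigma\eps,W+\sigma c_{x+\sigma\eps})$. The Markov property gives
\[
 m_+(x+\eps)+m_-(x-\eps)=(1+\lambda\eps^2)\big(m_+(x)+m_-(x)\big).
\]
In terms of $D(x)=m_+(x+\eps)-m_-(x)$ this reads
\[
 D(x)-D(x-\eps)=2\lambda\eps^2\,\Pp(M\ge-x).
\]
As $D(x)\to0$ for $x\to-\infty$, two summations give
\begin{equation}\label{sum1}
 \sum_{x<0}D(x)=2\lambda\eps^2\sum_{j\ge1}j\,\Pp(M\ge j\eps)\ge\lambda\,\Ee M^2 .
\end{equation}

We now compute this sum in another way. We have $f^-(x,W)=f^+(x,W-2c_x)$, so the Cameron--Martin formula shows that $m_+(x)-m_-(x)=\Ee\big(f^+(x,W)Y_x\big)$. The differences $m_+(x+\eps)-m_+(x)$ add up to $1$. Therefore
\begin{equation}\label{sum2}
 \sum_{x<0}D(x)=1+\Ee\sum_{x<0}f^+(x,W)Y_x .
\end{equation}
By Lemma \ref{monotone} there is a random variable $\xi\ge0$, with values in $\eps\Z$, such that $\Pp(\xi\ge r\mid W)=f^+(-r,W)$. The last expectation in \eqref{sum2} equals $\Ee\Psi(\xi)$. By \eqref{mM}, $\Pp(\xi\ge r)\le2\,\Pp(M\ge r)$, and so $\|\xi\|\le\sqrt2\,\|M\|$. Combining \eqref{sum1} and \eqref{sum2}, we obtain
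\[
 \lambda\|M\|^2\le1+\Ee\big(\Xi\,(R+\xi)\big)\le1+\|\Xi\|\big(R+\sqrt2\,\|M\|\big).
\]
Recall that $\lambda=R^{H-2}$. For small $\eps$, Lemma \ref{potential} turns this into $(\|M\|/R)^2\le C(1+\|M\|/R)$. Thus $\|M\|\le CR$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reference}]
\emph{Step 1}. Let $F\in L^2(\mu)$ be the solution of
\begin{equation}\label{discres}
 (1+\lambda\eps^2-P)F=\eps\theta .
\end{equation}
By Lemma \ref{stationary}, the stationary chain satisfies $\Ee\,\sigma_i\sigma_{i+j}=\ip\theta{P^{j-1}\theta}_\mu$ for $j\ge1$. Dropping the diagonal terms in the expansion of $Z_N^2$, we get
\[
 \Ee Z_N^2\ge2\eps^2\sum_{i\ge0}\sum_{j\ge1}z^{i+j+1}\ip\theta{P^{j-1}\theta}_\mu=\frac2{\lambda\eps}\ip\theta F_\mu .
\]
We take the scalar product of \eqref{discres} with $F$ and use \eqref{forms} and Proposition \ref{walk}. For small $\eps$ this gives
\begin{equation}\label{energy}
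 \frac\lambda2\sum_\sigma\|F^\sigma\|^2+\frac1{4\eps^2}\sum_\sigma\|(U_\eps-1)F^\sigma\|^2=\frac1\eps\ip\theta F_\mu\le C\lambda R^2 .
\end{equation}
Put $u^\eps=\frac12(F^++F^-)$ and $d^\eps=\frac12(F^+-F^-)$. By \eqref{energy}, $u^\eps$ and $\eps^{-1}(U_\eps-1)u^\eps$ are bounded in $L^2(\gamma)$. Along a sequence $\eps\to0$ they converge weakly to some $\wt u$ and to $\nabla\wt u$, respectively, and
\[
 \|\wt u\|_+^2\le C\lambda R^2=C\lambda^{1-2\nu}.
\]
Note also that $F$ is bounded in $L^2(\gamma)$, because $d\mu/d\gamma\ge e^{-|c|^2/2}$.

\smallskip\noindent\emph{Step 2}. Let $Q$ be a real polynomial in variables $W(f)$ with $f\in\hh\cap C_c^\infty$. In the rest of the proof, error terms may depend on $Q$ and $\lambda$. We have the finite expansion
\[
 Q^\sigma=\sum_j\frac{(\sigma\eps)^j}{j!}\,a(h_\eps)^jQ .
\]
The kernels of $a(h_\eps)^jQ$ are bounded and supported in a compact set, uniformly in $\eps$. Hence, in $L^2(\gamma)$,
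\[
 (U_{-\sigma\eps}-1)Q^\sigma=-\sigma\eps\nabla Q+\eps^2\big(\tfrac12\nabla^2Q-\nabla a(h_\eps)Q\big)+O(\eps^3).
\]
Moreover,
\[
 \eps^{-1}\ip Q\theta_\mu=\eps^{-1}\Ee\big(\sigma Q(W+\sigma c)\big)\longrightarrow\int\wt h\,Q_1\,dk=\ip Q{\wt\varphi}.
\]
We test \eqref{discres} against $\eps^{-2}Q$ and use \eqref{forms} to find that
\begin{equation}\label{tested}
 \big\langle\lambda Q-\tfrac12\nabla^2Q+\nabla a(h_\eps)Q,\,u^\eps\big\rangle+\eps^{-1}\ip{\nabla Q}{d^\eps}=\ip Q{\wt\varphi}+o(1).
\end{equation}
In the first term $a(h_\eps)Q\to a(\wt h)Q$, in norm and with kernels of fixed compact support. So we can pass to the limit there.

\smallskip\noindent\emph{Step 3}. It remains to identify the limit of the second term in \eqref{tested}. Write $a^*=a^*(c)$. For a polynomial $Q'$, the Cameron--Martin formula can be written as $\ip{Q'}{F^\sigma}=\ip{e^{\sigma a^*}Q'}F$. The exponential series converges, since $\|(a^*)^jQ'\|\le|c|^j\sqrt{(n+j)!/n!}\,\|Q'\|$ when $Q'$ has degree $n$. Consequently,
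\[
 \ip{\nabla Q}{d^\eps}-\ip{a^*\nabla Q}{u^\eps}=\big\langle(\sinh a^*-a^*\cosh a^*)\nabla Q,\,F\big\rangle=O(|c|^3)=O(\eps^{3/2}).
\]
So the second term in \eqref{tested} equals $\ip{a^*(h_\eps)\nabla Q}{u^\eps}+o(1)$.

Split $h_\eps$ into its parts on $\{|k|\le K\}$ and on $\{|k|>K\}$. The first part converges in $\hh$. Suppose that $|q|\le K/2$ on the supports of the kernels of $Q$. Consider a summand of $a^*(h_\eps\I_{\{|k|>K\}})\nabla Q$ in which $k_j$ is the new variable. On its support $|k_j|/2\le|q|\le3\pi/(2\eps)$, and so $\eps^{-1}|e^{i\eps q}-1|\ge|k_j|/C$. By the Cauchy--Schwarz inequality, the contribution of the second part is at most a constant times
\[
 \Big(\int_{|k|>K}k^{-2}\,dk\Big)^{1/2}\big\|\eps^{-1}(U_\eps-1)u^\eps\big\|=O(K^{-1/2}),
\]
uniformly in small $\eps$. The same bound holds with $\wt h$ and $\wt u$ in place of $h_\eps$ and $u^\eps$. Letting $\eps\to0$ and then $K\to\infty$, we arrive at
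\[
 \big\langle\lambda Q-\tfrac12\nabla^2Q+\nabla a(\wt h)Q+a^*(\wt h)\nabla Q,\,\wt u\big\rangle=\ip Q{\wt\varphi},
\]
where the integrals of the kernels converge absolutely. By Fubini's theorem the left hand side is $\ip Q{(\lambda-G_{\wt h})\wt u}$. Taking for $Q$ all Wick monomials, we obtain \eqref{refeq}.
\end{proof}

\section{Comparison of resolvent equations}\label{sec4}

We will show that the size of the resolvent depends only on the behavior of the kernel near zero frequency. No monotonicity is needed for this.

\begin{proposition}\label{compare}
Let $h$ and $\wt h$ be bounded, even and nonnegative. Assume that $h\in\hh$ and that on some interval $[-k_0,k_0]$, $0<k_0\le1$,
\[
 h(k)^2\le C|k|^\alpha,\qquad \wt h=\rho h,
\]
where $\alpha>0$ and $\rho$ is an even Lipschitz function with $\rho(0)=1$ and $1/2\le\rho\le2$. Let $\lambda>0$ and let $\wt u$ be a solution of \eqref{refeq} with $\|\wt u\|_+<\infty$. Then there is $u\in L^2(\gamma)$, with kernels vanishing outside $(-k_0,k_0)^n$, such that for $\varphi=W(h)$,
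\[
 \|u\|_+\le C\|\wt u\|_+,\qquad\|(\lambda-G_h)u-\varphi\|_-\le C(1+\|\wt u\|_+).
\]
The constant does not depend on $\lambda$.
\end{proposition}

\begin{proof}
Put
\[
 s(k)=\max(1-|k|/k_0,\,0),\qquad\kappa=1-s^2,\qquad\chi=s\rho,\qquad\chi_1=s/\rho,
\]
where $\chi$ and $\chi_1$ are zero outside $[-k_0,k_0]$. These two functions are even, bounded and Lipschitz, and they equal $1$ at $0$. On the whole line,
\begin{equation}\label{match}
 s\wt h=\chi h,\qquad sh=\chi_1\wt h .
\end{equation}
We will need two estimates. First, $\kappa(k)\ge\min(1,|k|)$ and $\alpha>0$, so
\begin{equation}\label{finite}
 \int\frac{h(k)^2}{\kappa(k)}\,dk<\infty,\qquad
 \sup_{y\in\R}\int\frac{\wt h(k)^2}{\kappa(k)}\min(1,|y+k|^{-2})\,dk<\infty .
\end{equation}
Second, for all $n$ and $k_1,\dots,k_n$,
\begin{equation}\label{one}
 \sum_{j=1}^n\kappa(k_j)\prod_{i\ne j}s(k_i)^2\le1 .
\end{equation}
Indeed, the sum is the probability that exactly one of $n$ independent events with probabilities $\kappa(k_j)$ occurs. This inequality will make our bounds uniform in the order of the chaos.

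Let $\Gamma$ be the operator which multiplies the $n$-th kernel by $\prod_{i=1}^ns(k_i)$, and define
\[
 u=\chi(q)\Gamma\wt u .
\]
The claims about the support and about $\|u\|_+$ are clear. We multiply \eqref{refeq} by $\chi_1(q)\Gamma$ and subtract it from $(\lambda-G_h)u$. The result is
\[
 (\lambda-G_h)u-\varphi=\mathrm{I}+\mathrm{II}-\mathrm{III}-\mathrm{IV},
\]
where
\begin{align*}
 \mathrm{I}&=(\lambda+q^2/2)\big(\chi(q)-\chi_1(q)\big)\Gamma\wt u,&
 \mathrm{III}&=a^*(h)\nabla u-\chi_1(q)\Gamma a^*(\wt h)\nabla\wt u,\\
 \mathrm{II}&=\chi_1(q)\Gamma\wt\varphi-\varphi,&
 \mathrm{IV}&=\nabla a(h)u-\chi_1(q)\Gamma\nabla a(\wt h)\wt u .
\end{align*}
Obviously $\|\mathrm I\|_-\le C\|\wt u\|_+$. By \eqref{match}, the only kernel of $\mathrm{II}$ is $-\kappa h$. Since $\kappa(k)\le C|k|$, we have $\|\mathrm{II}\|_-\le C$.

Write $\phi=\nabla\wt u$. By \eqref{match},
\[
 \mathrm{III}_n=\frac1n\sum_{j=1}^nh(k_j)\big[\chi(q-k_j)-\chi_1(q)\chi(k_j)\big]\Big(\prod_{i\ne j}s(k_i)\Big)\phi_{n-1}((k_i)_{i\ne j}).
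\]
The expression in square brackets vanishes for $q=0$, so its absolute value is at most $C|q|$. The Cauchy--Schwarz inequality and \eqref{one} give
\[
 \frac{|\mathrm{III}_n|^2}{q^2}\le\frac C{n^2}\sum_{j=1}^n\frac{h(k_j)^2}{\kappa(k_j)}\,\big|\phi_{n-1}((k_i)_{i\ne j})\big|^2 .
\]
By \eqref{finite},
\[
 n!\int q^{-2}|\mathrm{III}_n|^2\le C(n-1)!\int|\phi_{n-1}|^2 .
\]
Summing over $n$, we get $\|\mathrm{III}\|_-\le C\|\phi\|$.

Using \eqref{match} once more, we find that
\[
 \mathrm{IV}_n=iq\,(n+1)\Big(\prod_{i=1}^ns(k_i)\Big)\int\wt h(k)\big[\chi_1(k)\chi(q+k)-\chi_1(q)\big]\wt u_{n+1}(k,k_1,\dots,k_n)\,dk .
\]
This time the expression in square brackets vanishes for $q+k=0$, so its absolute value is at most $C\min(1,|q+k|)$. We also have $|\phi_{n+1}|=|q+k|\,|\wt u_{n+1}|$. By the Cauchy--Schwarz inequality and \eqref{finite},
\[
 \frac{|\mathrm{IV}_n|^2}{q^2}\le C(n+1)^2\int\kappa(k)\Big(\prod_{i=1}^ns(k_i)^2\Big)|\phi_{n+1}(k,k_1,\dots,k_n)|^2\,dk .
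\]
We integrate over $k_1,\dots,k_n$ and use the symmetry of $\phi_{n+1}$ together with \eqref{one}. This yields
\[
 n!\int q^{-2}|\mathrm{IV}_n|^2\le C(n+1)!\int|\phi_{n+1}|^2 .
\]
Since $\mathrm{IV}_0=0$, it follows that $\|\mathrm{IV}\|_-\le C\|\phi\|$. Finally, $\|\phi\|\le\sqrt2\,\|\wt u\|_+$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{corrector}]
Take $J$ from Lemma \ref{tail}. By (A1) and the boundedness of $\Theta$, we have $\Theta(p)\le C|p|^\alpha$ for all $p$, so Theorem \ref{reference} applies. The functions $h=(\wh b/2\pi)^{1/2}$ and $\wt h=(\Theta/2\pi)^{1/2}$ satisfy the assumptions of Proposition \ref{compare}, with $\rho=(\Theta/\wh b)^{1/2}$ and a small $k_0$. We may assume that $h(k)>0$ for $0<|k|\le k_0$. Since $\lambda^{1/2-\nu}\ge1$, we obtain $u$ such that $u$ and $e=(\lambda-G_h)u-\varphi$ satisfy
\begin{equation}\label{last}
 \|u\|_++\|e\|_-\le C\lambda^{1/2-\nu}.
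\end{equation}

It remains to replace $u$ by a polynomial. Let $\Pi_L$ multiply the $n$-th kernel by $\max(1-n/L,0)$. Then $\Pi_Lu\in\calH_{L,k_0}$, and $\Pi_L$ is a contraction for both norms \eqref{norms}. We have
\[
 (\lambda-G_h)\Pi_Lu-\varphi=\Pi_Le-L^{-1}\varphi-(G_h\Pi_L-\Pi_LG_h)u .
\]
The commutator involves only chaoses of order at most $L$. On these, $a(h)$ and $a^*(h)$ have norm at most $\sqrt L\,|h|$, while consecutive multipliers of $\Pi_L$ differ by $1/L$. Hence
\[
 \|(G_h\Pi_L-\Pi_LG_h)u\|_-\le L^{-1/2}|h|\big(\lambda^{-1/2}\|\nabla u\|+\sqrt2\,\|u\|\big),
\]
which tends to $0$ as $L\to\infty$. So for large $L$, depending on $\lambda$, the bound \eqref{last} holds for $\Pi_Lu$ with twice the constant. The set $\calP\cap\calH_{L,k_0}$ is dense in $\calH_{L,k_0}$, and $\nabla$ and $G_h$ are bounded on that space. Any $g\in\calP\cap\calH_{L,k_0}$ sufficiently close to $\Pi_Lu$ therefore has the required property.
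\end{proof}

\end{document}
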